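# Counterexamples to the Massey vanishing conjecture and the kernel unipotent conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove the Massey Vanishing Conjecture of Mináč and Tân. For every odd prime $p$ we give an explicit fourfold Massey product in the mod $p$ Galois cohomology of a field that is defined but does not contain zero. For every $n\ge4$ and every prime $p>4n^3$ we give an $n$-fold example. The fields can be taken finitely generated over $\mathbb Q$, or to be function fields of complex threefolds. We also disprove the Kernel Unipotent Conjecture on the Zassenhaus filtration, for every prime $p$.

## 1. Introduction

Let $p$ be a prime and $F$ a field containing a primitive $p$th root of unity $\zeta$. Let $G_F$ be its absolute Galois group and $G_F(p)$ the maximal pro-$p$ quotient. A central problem is to decide which pro-$p$ groups occur as $G_F(p)$. The guiding expectation is that $G_F(p)$ is controlled by the quadratic algebra $H^\bullet(G_F,\mathbb F_p)$. Mináč, Pasini, Quadrelli and Tân [MPQT] develop it through Koszul duality and the Zassenhaus filtration $G_{(n)}$, and confirm it for groups of elementary type. Two conjectures of Mináč and Tân express the same expectation for all fields, in terms of unipotent representations. We show that both are false.

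Let $U_{n+1}$ be the group of upper unitriangular matrices of size $n+1$. Let $\overline U_{n+1}$ be its quotient by the centre, obtained by forgetting the upper right corner. Let $\chi_1,\dots,\chi_n\in H^1(G_F,\mathbb F_p)$. By Dwyer's theorem [Dw], the Massey product $\langle\chi_1,\dots,\chi_n\rangle$

* is *defined* if and only if there is a continuous homomorphism $G_F\to\overline U_{n+1}(\mathbb F_p)$ with superdiagonal $(\chi_1,\dots,\chi_n)$;
* *vanishes*, that is, contains $0$, if and only if there is such a homomorphism to $U_{n+1}(\mathbb F_p)$.

**Massey Vanishing Conjecture** [MT1, MT3]. *For $n\ge3$, every defined $n$-fold Massey product of classes in $H^1(G_F,\mathbb F_p)$ vanishes.*

**Kernel Unipotent Conjecture** [MT1, MT3]. *For $G=G_F(p)$ and $n\ge3$, the subgroup $G_{(n)}$ is the intersection of the kernels of all continuous homomorphisms $G\to U_n(\mathbb F_p)$.*

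### Previous results

The first conjecture grew out of work of Hopkins and Wickelgren [HoW]. The main known cases are:

* $n=3$, for all $F$ and $p$, by Matzri, Efrat–Matzri [EM] and Mináč–Tân [MT1, MT2];
* number fields, for all $n$ and $p$, by Harpaz–Wittenberg [HaW], after [GMT];
* $n=4$ and $p=2$, for all $F$, by Merkurjev–Scavia [MS1];
* $p$ odd and $G_F(p)$ of elementary type, by Quadrelli [Qu].

The known negative results concern stronger statements. Galois cochains need not be formal [Po]. A fourfold product need not be *defined* when the adjacent cup products are zero ([GMT, Example A.15], [MS2]). See [PQ, §1.4] for a recent account.

The second conjecture is known for $n=3$, for free pro-$p$ groups (Efrat [Ef]), for odd rigid fields, and for Demushkin groups when $n=4$. See [MT3, MTT].

### New results

Let $K$ be the completion of $\mathbb C_p(X,Y,Z)$ for the Gauss norm. We identify $K^\times/K^{\times p}$ with $H^1(G_K,\mathbb F_p)$ by means of $\zeta$.

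**Theorem A.** *Let $p$ be odd, and let $\pi\in\mathbb C_p$ satisfy $|\pi|=|\zeta-1|^{3p/5}$. Put*
$$a=1+\pi Z,\qquad b=1+\pi X,\qquad d=1+\pi Y.$$
*Then the Massey product $\langle a,b,bd,d\rangle$ over $K$ is defined and does not vanish.*

Together with [MS1], this settles the fourfold case: fourfold Massey vanishing holds over all fields if and only if $p=2$.

**Theorem B.** *Let $n\ge4$ and $p>4n^3$. Then some $n$-fold Massey product of classes in $H^1(G_K,\mathbb F_p)$ is defined and does not vanish.*

**Corollary.** *For $(n,p)$ as in Theorem A or B, the Massey Vanishing Conjecture fails over a finite extension of $\mathbb Q(\zeta)(X,Y,Z)$. It also fails over the function field of a complex threefold.*

**Theorem C.** *The Kernel Unipotent Conjecture fails for $F=\mathbb C(x,y)$, for every prime $p$ and every $n\ge5$.*

We do not decide Massey vanishing for $n\ge5$ and $p<4n^3$, which includes $p=2$. The kernel conjecture for $n=4$ and the Koszulity conjectures of [MPQT] are also not decided here.

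### The idea

We use $(\varphi,\Gamma)$-modules, due to Fontaine [Fo] and extended to imperfect residue fields by Andreatta [An] and others. They turn a unipotent representation of $G_K$ into a flat difference connection. The link between wild classes and differential forms goes back to Bloch and Kato [BK].

The key point is that the coefficients of this connection cannot have large poles. For the classes in Theorem A, this confines the connection, to leading order, to the first two superdiagonals. Flatness then becomes an overdetermined system. It can be solved away from the corner entry but not at the corner.

Sections 2–5 make this precise. Section 6 proves Theorem C and is independent of them.

## 2. The field and its tilt

Until Section 6, $p$ is odd and $G=G_K$. Let $\mathbf C$ be the completion of an algebraic closure of $K$. Choose compatible $p$-power roots of $\zeta,X,Y,Z$, and put
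$$K_\infty=K(X^{1/p^\infty},Y^{1/p^\infty},Z^{1/p^\infty}),\qquad H=G_{K_\infty},\qquad \Gamma=G/H\cong\mathbb Z_p^3 .$$

We use the following standard facts on tilting [Sch, §3].

The tilt $\mathbf C^\flat$ is a complete algebraically closed field of characteristic $p$. The group $G$ acts on it continuously and isometrically, fixing the algebraically closed subfield $\mathbb C_p^\flat$. The map $u\mapsto u^\sharp$ from $\mathbf C^\flat$ to $\mathbf C$ is multiplicative, $G$-equivariant and norm-preserving. It is additive modulo $p$ on integral elements, and it maps $\mathbb C_p^\flat$ onto $\mathbb C_p$.

The chosen roots define elements $\varepsilon=(1,\zeta,\dots)$ and $x,y,z$ of $\mathbf C^\flat$. Put $t=\varepsilon-1$. Then $|t|=|\zeta-1|^p$. We normalize the valuation $v$ by $v(t)=1$, so that $v(\zeta-1)=1/p$ and $v(p)=(p-1)/p$ in $\mathbf C$.

Let $E\subset\mathbf C^\flat$ be the completion of $\mathbb C_p^\flat(x,y,z)$ for the Gauss norm, and let $E^s$ be its separable closure in $\mathbf C^\flat$. The completion of $K_\infty$ is perfectoid, and its tilt is the completed perfection of $E$. Therefore, by [Sch, Theorem 3.7],
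$$H=\operatorname{Gal}(E^s/E).$$
The group $G$ preserves $E$ and $E^s$, and acts on $E$ through $\Gamma$. The group $\Gamma$ has topological generators $\sigma_x,\sigma_y,\sigma_z$. Each $\sigma_j$ multiplies the variable $j$ by $1+t$ and fixes the other two. Put $\Delta_j=\sigma_j-1$.

Fix compatible rational powers $t^r\in\mathbb C_p^\flat$. The symbol $O(t^r)$ denotes an element of valuation at least $r$, or a vector or matrix of such elements. We write $\mathfrak m$ for the set of elements of positive valuation, and $\varphi$ for the $p$th power map, applied entrywise to matrices.

**Lemma 1.**

1. *$v(gu-u)\ge v(u)+1$ for all $g\in\Gamma$ and $u\in E$.*
2. *There is a $\Gamma$-stable decomposition $E=E^p\oplus E'$ whose projections do not decrease $v$, such that $\min_j v(\Delta_ju)=v(u)+1$ for all $u\in E'$.*
3. *Every element of $E$ is congruent modulo $(\varphi-1)E$ to one whose $E^p$-component is $O(t^{-1})$.*

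*Proof.* (1) The element $g$ multiplies each monomial by a constant of the form $1+O(t)$. So $g(u)/u=1+O(t)$ for nonzero polynomials $u$, and hence for nonzero rational functions. The claim follows by continuity.

(2) The field $\mathbb C_p^\flat$ is perfect. So the monomials $\mathbf m=x^{a_x}y^{a_y}z^{a_z}$ with $0\le a_j<p$ form an orthonormal basis of $E$ over $E^p$. For rational functions this follows by clearing denominators with a $p$th power, and it passes to the completion.

Put $E'=\bigoplus_{\mathbf m\ne1}E^p\mathbf m$. Each summand is $\Gamma$-stable, and
$$\Delta_j(w^p\mathbf m)=\bigl((1+t)^{a_j}-1\bigr)w^p\mathbf m+(1+t)^{a_j}(\Delta_jw)^p\mathbf m .$$
If $a_j\neq0$, the first term has valuation $v(w^p)+1$. The second has valuation at least $v(w^p)+p$.

(3) Replace $w^p+u'$, where $u'\in E'$, by $w+u'$. The new $E^p$-component has valuation at least $v(w^p)/p$. Repeat this finitely many times. ∎

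For $u\in\mathfrak m$ put $\psi(u)=-\sum_{k\ge0}u^{p^k}$. This is the unique root in $\mathfrak m$ of $w^p-w=u$. The map $\psi$ is additive and preserves $v$.

Let $f\in E$ with $v(f)>-1$, and choose $\beta\in E^s$ with $\beta^p-\beta=f$. For $g\in G$ we have $gf-f\in\mathfrak m$ by Lemma 1. Hence
$$g\beta-\beta=\chi_f(g)+\psi(gf-f)\quad\text{for a unique }\chi_f(g)\in\mathbb F_p. \tag{1}$$
Reducing modulo $\mathfrak m$ shows that $\chi_f:G\to\mathbb F_p$ is a continuous homomorphism. It does not depend on $\beta$, and it is additive in $f$.

## 3. Unipotent representations

Write $U=U_{n+1}$ and $\overline U=\overline U_{n+1}$, with rows and columns numbered $0,\dots,n$. For an interval $I=[i,i']\subset[1,n]$, let $M_I$ be the entry of a matrix $M$ in position $(i-1,i')$. It lies on the $|I|$th superdiagonal. We write $M_i=M_{[i,i]}$. A sum $\sum_{I=I'I''}$ runs over the splittings of $I$ into two nonempty consecutive intervals.

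The first proposition shows that certain Massey products are defined.

**Proposition 2.** *Let $c,h>0$ be rational numbers with*
$$c+h\le1,\qquad p(1-c)\ge h+(n-2)c,\qquad ph\ge h+(n-3)c .$$
*Let $\Phi\in\overline U(E)$ satisfy $\Phi_I=O(t^{-c|I|})$ and $\sigma_j(\Phi)^{-1}\Phi=1+O(t^h)$ for $j=x,y,z$. Then $\langle\chi_{\Phi_1},\dots,\chi_{\Phi_n}\rangle$ is defined.*

*Proof.* We work in $\overline U$, so all intervals have length at most $n-1$. Put $Q_g=g(\Phi)^{-1}\Phi$. Since $Q_{gg'}=g(Q_{g'})Q_g$, the elements $g\in\Gamma$ with $Q_g=1+O(t^h)$ form a closed subgroup. This subgroup is therefore all of $\Gamma$.

Fix $g$. We claim that there is a unique $A\in\overline U(E)$ with $A\equiv1\bmod\mathfrak m$ and
$$g(\Phi)\,A=\varphi(A)\,\Phi. \tag{2}$$
The equation says that $A=Q_g+g(\Phi)^{-1}(\varphi(A)-1)\Phi$. Entrywise, it reads
$$A_I-A_I^p=(Q_g)_I+\sum_{J\subsetneq I}O\bigl(t^{-c(|I|-|J|)}\bigr)\,A_J^p .$$
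We solve it by induction on $|I|$, using $\psi$. For $|I|=1$ we get $A_I=O(t^{1-c})$. For $|I|\ge2$ the numerical hypotheses show inductively that the right side is $O(t^h)$, so $A_I=O(t^h)$. This proves the claim.

Call the solution $A_g$. It depends continuously on $g$, and uniqueness gives $A_{gg'}=g(A_{g'})A_g$.

By solving successive Artin–Schreier equations, choose $B\in\overline U(E^s)$ with $\varphi(B)=\Phi B$. For $g\in G$ put
$$\rho(g)=B^{-1}A_g^{-1}g(B).$$
By (2), $\rho(g)$ is fixed by $\varphi$, so it lies in $\overline U(\mathbb F_p)$. The map $\rho$ is continuous, and the identity for $A_{gg'}$ makes it a homomorphism. By (1), its superdiagonal is $(\chi_{\Phi_1},\dots,\chi_{\Phi_n})$. ∎

The second proposition bounds the connection attached to an arbitrary representation. Given matrices $A_x,A_y,A_z\in U(E)$, put
$$\omega_I=(\omega_I^x,\omega_I^y,\omega_I^z)\in E^3,\qquad \omega_I^j=(A_j)_I .$$

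**Proposition 3.** *Let $f_1,\dots,f_n\in E$ have valuation greater than $-1$, and suppose that $\langle\chi_{f_1},\dots,\chi_{f_n}\rangle$ vanishes. Then there are $\Phi,A_x,A_y,A_z\in U(E)$ with the following properties.*

1. *$\sigma_j(A_k)A_j=\sigma_k(A_j)A_k$ for all $j,k$.*
2. *$\Phi_i=f_i$ and $\omega_i^j=\psi(\Delta_jf_i)$.*
3. *Let $|I|\ge2$ and $r\ge0$. Suppose that for all $j$*
$$R_I^j:=\sum_{I=I'I''}\Bigl(\sigma_j(\Phi_{I'})\,\omega^j_{I''}-(\omega^j_{I'})^p\,\Phi_{I''}\Bigr)=O(t^{-r}).$$
*Then $\omega_I=O(t^{-r/p})$ and $\Phi_I=O(t^{-1-r})$.*
4. *For all $I$, we have $\omega_I=O(t^{-(|I|-1)/p})$ and $\Phi_I=O(t^{-|I|})$.*

*Proof.* Let $\rho:G\to U(\mathbb F_p)$ have superdiagonal $(\chi_{f_i})$. The additive form of Hilbert's Theorem 90 shows that $H^1(H,U(E^s))$ is trivial. So there is $B\in U(E^s)$ with $g(B)=B\rho(g)$ for all $g\in H$. Put
$$\Phi=\varphi(B)B^{-1},\qquad A_g=g(B)\rho(g)^{-1}B^{-1}\quad(g\in G).$$
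These matrices are $H$-invariant, so they lie in $U(E)$. They satisfy (2) and $A_{gg'}=g(A_{g'})A_g$. Moreover $A_g$ depends only on the image of $g$ in $\Gamma$. Put $A_j=A_{\sigma_j}$. Since $\Gamma$ is abelian, property 1 holds.

We may multiply $B$ on the left by any element of $U(E)$. By (1), $B_i$ differs from a root of $\beta^p-\beta=f_i$ by an element of $E$. So we may assume that $B_i$ is such a root. Then property 2 follows from (1).

Now multiply $B$ on the left by the elementary matrix with entry $u$ at $I$. This adds $u^p-u$ to $\Phi_I$. Any other entry of $\Phi$ that changes belongs to an interval strictly containing $I$. By Lemma 1(3) and induction on $|I|$, we may therefore assume that the $E^p$-component of $\Phi_I$ is $O(t^{-1})$ whenever $|I|\ge2$.

To prove property 3, put $w=\omega^j_I$. The $I$-entry of (2) reads
$$w^p-w=\Delta_j\Phi_I+R_I^j .$$
The $E^p$-component of $\Delta_j\Phi_I$ is integral. Projecting to $E^p$ thus gives $p\,v(w)\ge\min(v(w),-r)$. If $v(w)<0$, then $p\,v(w)<v(w)$, so $p\,v(w)\ge-r$. In all cases $v(w)\ge-r/p$.

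Let $\Phi_I'$ be the $E'$-component of $\Phi_I$. Projecting to $E'$ gives $\Delta_j\Phi'_I=O(t^{-r})$ for all $j$. By Lemma 1(2), $\Phi_I'=O(t^{-1-r})$. This proves property 3.

Property 4 follows by induction on $|I|$, taking $r=|I|-1$. ∎

For $\omega,\omega'\in E^3$ define elements of $\bigwedge^2E^3$ by
$$(\omega\wedge\omega')^{jk}=\omega^j\omega'^k-\omega^k\omega'^j,\qquad (D\omega)^{jk}=\Delta_j\omega^k-\Delta_k\omega^j .$$
The operator $D$ is additive, and $v(D\omega)\ge v(\omega)+1$. Property 1 can be written as
$$A_jA_k-A_kA_j=\Delta_j(A_k)A_j-\Delta_k(A_j)A_k .$$
Taking $I$-entries gives the *flatness relation*
$$\sum_{I=I'I''}\omega_{I'}\wedge\omega_{I''}=D\omega_I+\epsilon_I,\qquad v(\epsilon_I)\ge1+\min_{I=I'I''}\bigl(v(\omega_{I'})+v(\omega_{I''})\bigr). \tag{3}$$

## 4. Proof of Theorem A

Put $\lambda=\zeta-1$. Choose $\theta\in\mathbb C_p^\flat$ with $\theta^\sharp=\pi/\lambda^p$, so that $v(\theta)=-2/5$. Let
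$$(f_1,f_2,f_3,f_4)=\bigl(\theta z,\ \theta x,\ \theta(x+y),\ \theta y\bigr).$$

### Step 1. The $\chi_{f_i}$ are the Kummer characters of $a,b,bd,d$

By symmetry and additivity it suffices to treat $f=\theta x$. All congruences in this step are modulo $\mathfrak m$.

Let $\beta^p-\beta=f$, so that $v(\beta)=-2/(5p)$. Since $v(p)>2/5$, the map $\sharp$ is additive modulo $\mathfrak m$ on elements of valuation at least $-2/5$. Hence
$$(\beta^\sharp)^p-\beta^\sharp\equiv\pi X/\lambda^p,\qquad g\beta^\sharp-\beta^\sharp\equiv\chi_f(g).$$

Write a $p$th root of $b$ as $1+\lambda\eta$. Then
$$\eta^p+\sum_{i=1}^{p-1}\binom pi\lambda^{i-p}\eta^i=\pi X/\lambda^p .$$
The $i$th coefficient has valuation $(i-1)/p$, so $v(\eta)=-2/(5p)$. The terms with $2\le i\le p-1$ then lie in $\mathfrak m$. Also $p\lambda^{1-p}+1$ is divisible by $\lambda$, and $\lambda\eta\in\mathfrak m$. Thus $\eta^p-\eta\equiv\pi X/\lambda^p$.

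It follows that $\delta=\eta-\beta^\sharp$ satisfies $\delta^p\equiv\delta$, so $\delta\in\mathbb Z+\mathfrak m$. Therefore $g\eta-\eta\equiv\chi_f(g)$. On the other hand, if $g$ multiplies $1+\lambda\eta$ by $\zeta^k$, then
$$g\eta-\eta=(\zeta^k-1)(1+\lambda\eta)/\lambda\equiv k .$$
So $\chi_f$ is the Kummer character of $b$.

### Step 2. The product is defined

Consider the following element of $\overline U_5(\mathbb F_p[x,y,z])$:
$$P=\begin{pmatrix}1&z&xz&0&*\\&1&x&0&x^2y\\&&1&x+y&2xy+y^2/2\\&&&1&y\\&&&&1\end{pmatrix}.$$
Direct multiplication shows that $dP=P\,\Omega$ away from the corner, where
$$\Omega=\begin{pmatrix}0&dz&x\,dz&0&*\\&0&dx&-x(dx+dy)&0\\&&0&dx+dy&2y\,dx+x\,dy\\&&&0&dy\\&&&&0\end{pmatrix}.$$
The third superdiagonal of $\Omega$ is zero. We have $\sigma_x(P)=P+t\,x\,\partial_xP+O(t^2)$, and similarly for $y$ and $z$. So the entries of $\sigma_j(P)^{-1}P$ on the first three superdiagonals are $O(t)$, $O(t)$ and $O(t^2)$ respectively.

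Put $\Phi_I=\theta^{|I|}P_I$. This amounts to conjugating $P$ by a constant diagonal matrix. The entries of $\sigma_j(\Phi)^{-1}\Phi$ on the three superdiagonals are therefore $O(t^{3/5})$, $O(t^{1/5})$ and $O(t^{4/5})$.

Apply Proposition 2 with $n=4$, $c=2/5$ and $h=1/5$. Its numerical hypotheses hold because $p\ge3$. Since $\Phi_i=f_i$, the product is defined.

### Step 3. The product does not vanish

Suppose that it vanishes, and apply Proposition 3. To avoid fractions, put $\operatorname{ord}=15v$. Property 2 gives the first column of lower bounds below, and property 3 gives the others in turn.

| length of $I$ | 1 | 2 | 3 | 4 |
|---|---|---|---|---|
| $\operatorname{ord}R_I^j\ge$ | | $0$ | $-6$ | $-15$ |
| $\operatorname{ord}\omega_I\ge$ | $9$ | $0$ | $-6/p$ | $-15/p$ |
| $\operatorname{ord}\Phi_I\ge$ | $-6$ | $-15$ | $-21$ | $-30$ |

Since $p\ge3$, we have $\operatorname{ord}\omega_I\ge-2$ in length 3 and $\operatorname{ord}\omega_I\ge-5$ in length 4.

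The vectors $\mathbf x=(x,0,0)$, $\mathbf s=(x,y,0)$ and $\mathbf z=(0,0,z)$ form a basis of $\mathcal O_E^3$. By property 2,
$$(\omega_1,\omega_2,\omega_3,\omega_4)=-t\theta\,\bigl((\mathbf z,\ \mathbf x,\ \mathbf s,\ \mathbf s-\mathbf x)+O(t)\bigr),\qquad\operatorname{ord}(t\theta)=9 .$$
Put $u=\omega_{[1,2]}$, $m=\omega_{[2,3]}$ and $w=\omega_{[3,4]}$. These vectors are integral. Write $u=u_{\mathbf x}\mathbf x+u_{\mathbf s}\mathbf s+u_{\mathbf z}\mathbf z$, and similarly for $m$ and $w$. We now apply (3) to intervals of each length.

*Length 2.* Both $Dm$ and $Dw$ have the form $(t\theta)^2(\mathbf x\wedge\mathbf s+O(t))$. Since $p\ne2$, both $Dm$ and $D(m+w)$ have order exactly $18$. The operator $D$ raises orders by at least $15$, so
$$\operatorname{ord}m\le3,\qquad\operatorname{ord}(m+w)\le3. \tag{4}$$

*Length 3.* The right side of (3) has order at least $13$. Divide by $-t\theta$, and write $\equiv$ for congruence modulo elements of order at least $4$. The intervals $[1,3]$ and $[2,4]$ give
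$$\mathbf z\wedge m+u\wedge\mathbf s\equiv0,\qquad \mathbf x\wedge(m+w)+m\wedge\mathbf s\equiv0 .$$
The first relation gives
$$m_{\mathbf x}\equiv0,\qquad u_{\mathbf x}\equiv0,\qquad u_{\mathbf z}\equiv-m_{\mathbf s}.$$
The second then gives
$$m_{\mathbf z}\equiv0,\qquad w_{\mathbf z}\equiv0,\qquad m_{\mathbf s}+w_{\mathbf s}\equiv0 .$$
Thus $m\equiv-u_{\mathbf z}\mathbf s$ and $m+w\equiv w_{\mathbf x}\mathbf x$. Combining this with (4), we obtain
$$\operatorname{ord}u_{\mathbf z}\le3,\quad\operatorname{ord}w_{\mathbf x}\le3,\quad\operatorname{ord}u_{\mathbf x}\ge4,\quad\operatorname{ord}w_{\mathbf z}\ge4. \tag{5}$$

*Length 4.* The right side of (3) has order at least $10$. The terms $\omega_1\wedge\omega_{[2,4]}$ and $\omega_{[1,3]}\wedge\omega_4$ have order at least $7$. Hence $\operatorname{ord}(u\wedge w)\ge7$.

But the coefficient of $\mathbf x\wedge\mathbf z$ in $u\wedge w$ is $u_{\mathbf x}w_{\mathbf z}-u_{\mathbf z}w_{\mathbf x}$. By (5) it has order at most $6$. This contradiction proves Theorem A. ∎

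## 5. Proofs of Theorem B and the Corollary

Let $n\ge4$ and $p>4n^3$. Put
$$s=\frac1{2n},\qquad e=\frac1{4n},\qquad h=\frac1{4n^2},\qquad c=1-s-h .$$
Then
$$n/p<h,\qquad (n-1)h<e,\qquad e\le s-h,\qquad e\le1-2s-h .$$
Put $x_0=t^{-c}x$, $y_0=t^{-s}y$ and $z_0=t^{-s}z$, and let
$$f_1=z_0,\qquad f_i=x_0+(i-2)y_0\quad(2\le i\le n-1),\qquad f_n=y_0 .$$
We show that $\langle\chi_{f_1},\dots,\chi_{f_n}\rangle$ is defined and does not vanish.

### Step 1. The product is defined

Let $\mathbf e_0,\dots,\mathbf e_n$ be the standard row vectors. Define strictly upper triangular matrices $T$ and $L$ by
$$\mathbf e_rT=\mathbf e_{r+1},\qquad \mathbf e_rL=\mathbf e_{r+1}+y_0\mathbf e_{r+2}\qquad(1\le r\le n-2),$$
and $\mathbf e_0L=-z_0\mathbf e_2$. All other rows of $T$ and $L$ are zero.

Let $\Psi\in U(E)$ be the matrix with rows
$$\mathbf e_0\Psi=\mathbf e_0+z_0\sum_{r=1}^{n-2}(-y_0)^{r-1}\mathbf e_r,\qquad \mathbf e_r\Psi=\mathbf e_1L^{r-1}\ \ (1\le r\le n-1),\qquad \mathbf e_n\Psi=\mathbf e_n .$$
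The sum $\mathbf e_0\Psi L$ telescopes to a multiple of $\mathbf e_n$. The other rows of $\Psi L$ and $T\Psi$ agree. Hence $\Psi^{-1}T\Psi=L$ away from the corner. Each entry $\Psi_I$ is a homogeneous polynomial of degree $|I|$ in $y_0,z_0$ over $\mathbb F_p$.

Since $p>n$, we may put $\Phi=\exp(x_0T)\Psi$. Its superdiagonal is $(f_1,\dots,f_n)$, and $\Phi_I=O(t^{-c|I|})$. In $\overline U(E)$ we have
$$\sigma_x(\Phi)^{-1}\Phi=\exp(-t^{s+h}xL)=1+O(t^h).$$
For $j=y,z$ we have
$$\sigma_j(\Phi)^{-1}\Phi=\sigma_j(\Psi)^{-1}\Psi=1+O(t^{1-ns})=1+O(t^{1/2}).$$
Finally $p(1-c)>ph>n$. So Proposition 2 applies, and the product is defined.

### Step 2. The second superdiagonal

Suppose that the product vanishes, and apply Proposition 3. By property 2,
$$\omega_1=(0,0,\gamma),\qquad\omega_i=(\alpha,(i-2)\beta,0)\ \ (2\le i\le n-1),\qquad\omega_n=(0,\beta,0),$$
where $\alpha=\psi(tx_0)$, $\beta=\psi(ty_0)$ and $\gamma=\psi(tz_0)$. Thus $v(\alpha)=s+h$ and $v(\beta)=v(\gamma)=1-s$.

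Put $u_i=\omega_{[i,i+1]}$. We need these vectors to have at most small poles, and property 4 gives $u_i=O(t^{-1/p})$. By (3) and property 4,
$$\omega_i\wedge u_{i+1}+u_i\wedge\omega_{i+2}=O(t^{1-h})\qquad(1\le i\le n-2). \tag{6}$$

Put $\bar u_i=(u_i^y,u_i^z)$. Take the $xy$- and $xz$-components of (6) and divide by $\alpha$. Since $1-2s-2h\ge s$, we obtain, modulo $O(t^{s})$,
$$\bar u_1\equiv0,\qquad \bar u_2\equiv\dots\equiv\bar u_{n-2},\qquad\bar u_{n-1}\equiv0 .$$
The $yz$-components of (6) for $i=1$ and $i=n-2$ read
$$\gamma u_2^y+\beta u_1^z=O(t^{1-h}),\qquad (n-4)\beta u_{n-1}^z-\beta u_{n-2}^z=O(t^{1-h}).$$
So $u_2^y$ and $u_{n-2}^z$ are $O(t^{s-h})$. Therefore
$$\bar u_i=O(t^{s-h})\quad\text{for all }i. \tag{7}$$

Put $d_i=u_i^x$. Apply (3) to intervals of length 2 and use (7). Modulo $O(t^{1+s-h})$, we get
$$\Delta_zd_1\equiv\alpha\gamma,\qquad\Delta_zd_i\equiv0,\qquad\Delta_yd_i\equiv-\alpha\beta\qquad(2\le i\le n-1).$$
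Both $\alpha\beta$ and $\alpha\gamma$ have valuation $1+h$. Hence $v(\Delta_zd_1)=1+h$, and $v(d_i)\le h$ for $i\ge2$ by Lemma 1(1). Now write
$$\Delta_z(d_1\cdots d_{n-1})=\Delta_z(d_1)\,\sigma_z(d_2\cdots d_{n-1})+d_1\,\Delta_z(d_2\cdots d_{n-1}).$$
The first term has valuation at most $1+(n-1)h<1+e$. Since each $d_i$ is $O(t^{-1/p})$, the second term is $O(t^{1+s-2h})$. As $s-2h\ge e$, we conclude that
$$v\bigl(\Delta_z(d_1\cdots d_{n-1})\bigr)<1+e. \tag{8}$$

### Step 3. A determinant

For a matrix $N$, let $\mu(N)$ be its minor on rows $0,\dots,n-2$ and columns $2,\dots,n$. Put $M=A_x-1$. Since $\omega_1^x=\omega_n^x=0$, all nonzero entries of $M$ lie in this block. Hence $\mu(AMA^{-1})=\mu(M)$ for every $A\in U(E)$.

Each nonzero term of $\mu(M)$ is a product of $n-1$ entries $M_I$ with $\sum(|I|-1)=n-1$. By property 4, their poles total at most $(n-1)/p<h$. The diagonal term is $d_1\cdots d_{n-1}$. Every other nonzero term has a factor with $|I|=1$, and that factor equals $\alpha$. So
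$$\mu(M)=d_1\cdots d_{n-1}+O(t^s).$$
By (8), it follows that $v(\Delta_z\mu(M))<1+e$.

On the other hand, property 1 gives
$$\sigma_z(M)=A_zMA_z^{-1}+\Xi,\qquad\Xi=\Delta_x(A_z)A_xA_z^{-1}.$$
The entries of $\Xi$ satisfy:

* $\Xi_I=0$ for $|I|=1$, because $\sigma_x$ fixes $\gamma$;
* $\Xi_I=O(t^{1+s-h})$ for $|I|=2$, by (7);
* $\Xi_I=O(t^{1-(|I|-1)/p})$ for all $I$, by property 4.

Expand $\mu(M)=\mu(\sigma_z(M)-\Xi)$, and consider the terms containing an entry of $\Xi$. Those coming from the diagonal are $O(t^{1+s-2h})$. The others also contain a factor $\sigma_z(\alpha)$, so they are $O(t^{1+s})$. Hence $\Delta_z\mu(M)=O(t^{1+e})$. This contradiction proves Theorem B. ∎

### Proof of the Corollary

Let $F'$ be the algebraic closure of $\mathbb Q(X,Y,Z)$ in $K$. It is henselian. It is also dense in $K$, because it contains $\overline{\mathbb Q}(X,Y,Z)$. By Krasner's lemma, $G_K\to G_{F'}$ is an isomorphism.

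The homomorphism $G_{F'}\to\overline U_{n+1}(\mathbb F_p)$ constructed above extends to $G_F$ for some finite extension $F\subset F'$ of $\mathbb Q(\zeta)(X,Y,Z)$. Its superdiagonal gives a defined Massey product over $F$. This product does not vanish over $K$, so it does not vanish over any field between $F$ and $K$. In particular this applies to $F$ itself and to $F\cdot\mathbb C_p$, which is the function field of a threefold over $\mathbb C_p\cong\mathbb C$. ∎

## 6. Proof of Theorem C

Let $p$ be any prime, $n\ge5$, $F=\mathbb C(x,y)$ and $G=G_F(p)$. For a group $P$, let $L(P)=\bigoplus_iP_{(i)}/P_{(i+1)}$ be its Zassenhaus Lie algebra [MPQT, §3]. We construct a Lie element of degree $n-1$ that vanishes in every representation into $U_n(\mathbb F_p)$ but not in every finite quotient of $G$.

### Step 1. Three functionals

Choose an isomorphism $\mathbb C\cong\mathbb C_p$ and give $F$ the Gauss norm. The residue field is $k=\overline{\mathbb F}_p(x,y)$. For $a\in F^\times$, divide $a$ by a constant of the same norm, and let $\bar a\in k^\times$ be the reduction. It is well defined up to a constant. Define $\mathbb F_p$-linear maps from $H^1(G,\mathbb F_p)=F^\times/F^{\times p}$ to $k$ by
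$$\ell_x(a)=\partial_x\bar a/\bar a,\qquad\ell_y(a)=\partial_y\bar a/\bar a,\qquad\nu(a)=\operatorname{ord}_{y=0}(\bar a)\bmod p .$$
Put $\ell=(\ell_x,\ell_y)$. These maps have two properties.

(i) *If $\ell(a)=0$, then $\nu(a)=0$.* Indeed, $\bar a$ is then a $p$th power.

(ii) *If $a\cup b=0$, then $\ell(a)$ and $\ell(b)$ are linearly dependent over $k$.* By the Merkurjev–Suslin isomorphism $K_2(F)/p\cong H^2(G_F,\mathbb F_p)$ [MSu], it suffices to check that $\ell(a)\wedge\ell(1-a)=0$. If $|a|<1$ or $|1-a|<1$, one factor is zero. If $|a|>1$, the two factors are equal. Otherwise both are proportional to $(\partial_x\bar a,\partial_y\bar a)$.

Let $\rho:G\to P$ be a continuous homomorphism to a finite $p$-group. Composing with $\rho^*$ turns $\ell_x,\ell_y,\nu$ into elements of
$$\operatorname{Hom}(H^1(P,\mathbb F_p),k)=L_1(P)\otimes k .$$
Define
$$W(\rho)=\operatorname{ad}(\nu)^{n-5}\bigl[[\ell_x,\nu],[\ell_y,\nu]\bigr]\in L_{n-1}(P)\otimes k .$$
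This element is functorial in $P$.

### Step 2. The conjecture forces $W$ to vanish

First let $P=U_n(\mathbb F_p)$, and let $(a_1,\dots,a_{n-1})$ be the superdiagonal of $\rho$. Then $a_i\cup a_{i+1}=0$. The Lie algebra $L(P)$ consists of the strictly upper triangular matrices. The elements $\ell_x,\ell_y,\nu$ are the superdiagonal matrices with entries $\ell_x(a_i)$, $\ell_y(a_i)$ and $\nu(a_i)$.

If some $\ell(a_i)$ is zero, then by (i) all three matrices have $i$th entry zero. Every product of $n-1$ of them then vanishes. Otherwise, by (ii), all the $\ell(a_i)$ are proportional, so the matrices $\ell_x$ and $\ell_y$ are linearly dependent. In both cases $W(\rho)=0$.

Now assume the conjecture for $n$. Let $\rho:G\to Q$ be a finite quotient with $Q_{(n)}=1$. By compactness, $\rho$ factors through the image $P$ of $G$ in a finite product $U_n(\mathbb F_p)^r$. Since $P_{(n)}=1$, the group $L_{n-1}(P)=P_{(n-1)}$ embeds in $L_{n-1}(U_n(\mathbb F_p))^r$. By functoriality, $W$ vanishes for $P$, and hence $W(\rho)=0$.

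### Step 3. A quotient with $W\ne0$

Let $\Pi$ be the fundamental group of
$$\{(x,y)\in\mathbb C^2:\ x(x-1)\,y(y-1)(y-x)\ne0\}.$$
By the Riemann existence theorem, the finite $p$-group $Q=\Pi/\Pi_{(n)}$ is a quotient of $G$. We have $L_i(Q)=L_i(\Pi)$ for $i<n$.

The meridians $\xi_0,\xi_1,e_0,e_1,e_2$ of the five lines form the basis of $L_1(\Pi)$ dual to the Kummer classes of $x,\ x-1,\ y,\ y-1,\ y-x$. Thus
$$\ell_x=\frac{\xi_0}x+\frac{\xi_1}{x-1}+\frac{e_2}{x-y},\qquad \ell_y=\frac{e_0}y+\frac{e_1}{y-1}+\frac{e_2}{y-x},\qquad\nu=e_0 .$$
The local fundamental group at the double point $(1,0)$ gives $[\xi_1,e_0]=0$. The one at the triple point $(0,0)$ gives $[\xi_0+e_2,e_0]=0$. Hence
$$W=\frac{y}{x(x-y)(y-1)}\ \operatorname{ad}(e_0)^{n-5}\bigl[[e_2,e_0],[e_1,e_0]\bigr]. \tag{9}$$

To see that this is nonzero, we use the mod $p$ form of an observation of Falk and Randell [FR]. Projection to the $x$-line gives $\Pi=S\rtimes S'$. Here $S$ is free on meridians representing $e_0,e_1,e_2$, and $S'$ acts trivially on $S^{\mathrm{ab}}$.

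Let $S$ act on $\mathbb F_p[S]$ by left multiplication, and let $S'$ act by conjugation. This defines an action of $\Pi$. It is trivial on every $\mathfrak a^i/\mathfrak a^{i+1}$, where $\mathfrak a$ is the augmentation ideal. So each $g\in S\cap\Pi_{(i)}$ satisfies $g-1\in\mathfrak a^i$, and Jennings's theorem gives $g\in S_{(i)}$. Hence $L(S)\to L(\Pi)$ is injective.

Finally, $L(S)$ embeds in the free associative algebra $\operatorname{gr}\mathbb F_p[S]=\mathbb F_p\langle e_0,e_1,e_2\rangle$. In the Lie polynomial in (9), the word $e_0^{\,n-5}e_2e_0^2e_1$ has coefficient $-1$. So $W\ne0$, contradicting Step 2. This proves Theorem C. ∎
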